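\documentclass[reqno]{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\mb}{\bar m}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Counting probabilities of the Sine$_\beta$ process]
{Counting probabilities of the Sine$_\beta$ process and the
Dyson--Fogler--Shklovskii formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

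\begin{abstract}
We find the asymptotics, with relative error tending to zero, of the probability
that an interval of length $s$ contains exactly $n$ points of the Sine$_\beta$
process. The result holds for every $\beta>0$ as $n\to\infty$, uniformly for
$n^{-A}\leq s\leq n^{A}$ with any fixed $A$. In this range it proves the formula
predicted by Dyson and by Fogler and Shklovskii, including the local central
limit theorem, and supplies its power-law and constant factors.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A gas of charges with logarithmic repulsion resists changes of the number of
particles in an interval, and the cost of such a change can be guessed by treating
the gas as a charged fluid. In 1995 Dyson \cite{D-95} and, independently, Fogler and
Shklovskii \cite{FS-95} obtained in this way a formula in elliptic integrals for
the probability of finding exactly $n$ particles in a long interval. At inverse
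temperature $\beta=2$ the generating function of these probabilities is a
$\tau$-function of the fifth Painlev\'e equation \cite{JMMS-80}. For general
$\beta$ no such equation is available, and the formula has been confirmed only to
leading exponential order.

In this paper we prove the formula for every $\beta>0$ and determine the factors
which the fluid picture misses. One expression covers depleted intervals,
overcrowded intervals, and the Gaussian window between them.

The idea comes from the work of Kitaev and Pronko \cite{KP-16} on the six-vertex
model. To find asymptotics in large parameters, they substitute an expansion into a
differential equation with respect to another variable. This gives only the
derivatives of the terms, and the integration constants are taken from a
singular point of the equation, where the solution is known exactly for all values
of the parameters. For us the parameter is a chemical potential $v$, the
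variable is the length of the interval, and the singular point is at infinite
length. The sixth Painlev\'e equation of \cite{KP-16} is replaced by the
Kolmogorov equation of a diffusion, and the Wasow theorem by It\^o's formula.

\subsection{The model}

The circular $\beta$-ensemble consists of $k$ points on the unit circle with joint
density proportional to
$\prod_{i<j}|\rme^{\rmi\theta_i}-\rme^{\rmi\theta_j}|^\beta$. As $k\to\infty$, the
points $k\theta_j/2\pi$ converge to a stationary point process of unit density
\cite{KS-09}. It coincides \cite{N-14} with the bulk limit of the Gaussian
$\beta$-ensemble \cite{VV-09}, and is called the Sine$_\beta$ process. Throughout,
$\beta>0$ is fixed and
\[
\kappa=\beta/2,\qquad \lambda=\kappa+1/\kappa .
\]

\subsection{Counting probabilities}

Let $E_\beta(n;s)$ be the probability that exactly $n$ points lie in $(0,s)$, and
put $t=\pi s$. The prediction of \cite{D-95,FS-95} expresses $\log E_\beta(n;s)$ as
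an electrostatic energy plus an entropy term. Two limiting cases are listed as
conjectures in Forrester's survey \cite[Sect.~2.3]{F-12}. The first is a local
central limit theorem for $n\approx s$. The second states that for
$1\ll n\ll s$ the dependence on $s$ is given by
\begin{equation}\label{DFS}
\log E_\beta(n;s)\approx-\frac{\kappa t^2}{8}
+\Big(\kappa n+\frac{\kappa-1}{2}\Big)t
+\Big(\frac{n(1-\kappa-\kappa n)}{2}+\frac{\lambda-3}{4}\Big)\log s .
\end{equation}

For $\beta=1,2,4$ the asymptotics at fixed $n$ was found by Basor, Tracy, and Widom
\cite{BTW-92}. Local limit theorems based on the determinantal structure are due to
Forrester and Lebowitz \cite{FL-14}. The generating function for $\beta=2$ was
analysed in the elliptic region by Bothner, Deift, Its, and Krasovsky
\cite{BDIK-15}.

For general $\beta$, Valk\'o and Vir\'ag \cite{VV-10} proved \eqref{DFS} for $n=0$,
and central limit theorems were proved in \cite{K-08,KVV-12}. The result closest to
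ours is the large deviation principle of Holcomb and Valk\'o \cite{HV-15}, which
confirms the energy term up to an error $o(s^2)$ when $n\asymp s$. Recently,
Bourgade, Sodin, and Zeitouni \cite{BSZ-26} obtained deviation bounds for the
number of points and logarithmic asymptotics of Laplace transforms. Chhaibi,
M\'eliot, Najnudel, and Nikeghbali \cite{CMNN-26} proved Fisher--Hartwig
asymptotics for the circular $\beta$-ensemble. Their results on counting concern
fixed arcs, and leave aside individual counting probabilities and growing windows of
Sine$_\beta$.

\subsection{Main result: asymptotic formulas}

For $m<1$ define the complete elliptic integrals
\begin{align*}
K&=\int_0^{\pi/2}\frac{\rmd\phi}{\sqrt{1-m\sin^2\phi}},&
B&=\int_0^{\pi/2}\frac{m\cos^2\phi\,\rmd\phi}{\sqrt{1-m\sin^2\phi}},\\
\tilde K&=\re\int_0^{\pi/2}\frac{\rmd\phi}{\sqrt{\sin^2\phi-m}},&
\tilde B&=\re\int_0^{\pi/2}\sqrt{\sin^2\phi-m}\,\rmd\phi .
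\end{align*}
As $m$ increases, $B$ increases from $-\infty$ to $1$ and $\tilde B$ decreases from
$\infty$ to $0$, with $\tilde B(0)=1$. We also need the meromorphic continuation of
the Barnes zeta function $\zeta_\kappa(z)=\sum_{j,l\geq1}(l+\kappa j)^{-z}$, and the
function
\begin{equation}\label{defG}
\cG(v)=\lim_{k\to\infty}k^{-a^2/\kappa}\prod_{j=0}^{k}
\frac{\Gamma(1+\kappa j)^2}{|\Gamma(1+\kappa j+\rmi a)|^2},
\qquad a=\frac{v}{2\pi}.
\end{equation}
Below, $A\geq1$ is an arbitrary fixed number, and $\sim$ means that the ratio tends
to $1$ along every sequence satisfying the hypotheses.

\begin{theorem}\label{Th1}
Let $n\to\infty$, $n^{-A}\leq s\leq n^A$, and $|n-s|/\log n\to\infty$. Define $m$ by
\[
s\tilde B(m)=\hat n,\qquad \hat n\equiv n+\frac{\kappa-1}{2\kappa}\sgn(s-n).
\]
Then
\begin{multline}\label{fluid}
E_\beta(n;s)\sim\frac{\rme^{4\zeta_\kappa'(0)}}{8\pi^2}
\sqrt{\frac{\pi\kappa}{\tilde K}}
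\left(\frac{\kappa t|m|}{8}\right)^{\lambda/3-1}(1-m)^{-\lambda/24}
\\ \times
\exp\left\{-\frac{\kappa t^2}{8}\Big(m-\frac{4}{\pi}B\tilde B\Big)\right\}.
\end{multline}
\end{theorem}

\begin{theorem}\label{Th2}
Let $s\to\infty$ and $|n-s|\leq A\log s$. Then
\[
E_\beta(n;s)\sim\frac{\rme^{-(n-s)^2/2\sigma^2}}{\sqrt{2\pi}\,\sigma}\;
\cG\Big(\frac{n-s}{\sigma^2}\Big)^2,
\qquad \sigma^2=\frac{\log 2\pi s}{\pi^2\kappa}.
\]
\end{theorem}

Both theorems are limiting forms of one formula. For $v>-\kappa t$ define
$m=m(t,v)$ by
\begin{equation}\label{defm}
v=-\kappa tB(m),
\end{equation}
and set
\begin{gather*}
F(t,v)=F_0+2\log\cG(v)
+\frac{v^2}{2\pi^2\kappa}\Big(\log\frac{|v|}{2\pi\kappa}-\frac32\Big),
\qquad F_0=-\frac{\kappa t^2}{8}\Big(m+\frac4\pi B\tilde B\Big),\\
\Lambda(m)=\Big(\frac{\pi}{2K}\Big)^{1/2}
\Big(\frac{\pi m}{4B}\Big)^{\lambda/3-1}(1-m)^{-\lambda/24}.
\end{gather*}
The function $F$ is smooth, also at $v=0$; see \eqref{Ginf}. Subscripts $t$ and $v$
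on functions of $(t,v)$ denote partial derivatives.

\begin{theorem}\label{Th3}
Let $n\to\infty$ and $n^{-A}\leq s\leq n^A$. For large $n$ the equation
$F_v(t,v)=n$ has exactly one root $v$, and at this root
\[
E_\beta(n;s)\sim\frac{\Lambda(m)}{\sqrt{2\pi F_{vv}}}\,\rme^{F-vn}.
\]
\end{theorem}

\begin{remark}
The derivative of the exponent in \eqref{fluid} with respect to $\hat n$ is
$\kappa tB$. Hence, for fixed $n/s=\tilde B(m)\ne1$,
\[
\log E_\beta(n;s)=-\frac{\kappa t^2}{8}\Big(m-\frac4\pi B\tilde B\Big)
+\frac{\kappa-1}{2}\,t|B|+\frac{\lambda-3}{3}\log s+O(1).
\]
The first two terms are the energy and the entropy of \cite{D-95,FS-95}. Since
$\cG(0)=1$, Theorem~\ref{Th2} contains the local central limit theorem.
\end{remark}

\begin{remark}
For $0<m<1$ one has $\tilde B(m)=B(1-m)$. Thus \eqref{smallm} below gives, for
$s^{1/A}\leq n=o(s)$,
\begin{multline*}
\log E_\beta(n;s)=-\frac{\kappa t^2}{8}+\kappa\hat nt
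-\frac{\kappa\hat n^2}{2}\Big(\log\frac{4t}{\hat n}+\frac32\Big)
+\Big(\frac{3\lambda}{8}-1\Big)\log t\\
-\frac{\lambda}{24}\log n+\mathrm{const}+o(1)
+O\Big(\frac{n^3}{s}\log\frac sn\Big).
\end{multline*}
The coefficients of $t^2$, $t$, and $\log t$ are exactly those in \eqref{DFS}.
For $\beta=2$ the prefactor in \eqref{fluid} becomes
$2^{1/3}\rme^{4\zeta'(-1)}t^{-1/4}n^{-1/12}$, which agrees with the large $n$ limit
of the formula of \cite{BTW-92}.
\end{remark}

\section{Counting probabilities and a diffusion}\label{Sec:2}

In this section we express $E_\beta(n;s)$ through a one-dimensional diffusion and
compute the exponential moments of this diffusion at infinite time. They will serve
as the initial data.

\subsection{Pr\"ufer phases}

Let $\gamma_0,\gamma_1,\dots$ be independent points of the unit disc, where
$\gamma_j$ has density $\frac b\pi(1-|z|^2)^{b-1}$ with $b=\kappa(j+1)$. Let $\cF_k$
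be generated by $\gamma_0,\dots,\gamma_{k-1}$. For $|z|\leq1$ put
\begin{equation}\label{Szego}
Q_0=z,\quad Q_{j+1}=z\,\frac{Q_j-\bar\gamma_j}{1-\gamma_jQ_j},\qquad
Y_k(z)=-2\im\sum_{j<k}\log(1-\gamma_jQ_j).
\end{equation}
The sum is the logarithm of the reversed Szeg\H{o} polynomial. The law of the field
$Y_k$ is rotation invariant, and $Q_k(\rme^{\rmi\theta})=\rme^{\rmi\psi_k(\theta)}$
with $\psi_k(\theta)=(k+1)\theta+Y_k(\rme^{\rmi\theta})$. Write
$\Psi_k=\Psi_k(\theta)=\psi_k(\theta)-\psi_k(0)$. We use three known facts, the first
two from \cite{KS-09} and the third from \cite{CMN-18,CN-19}.

\begin{proposition}\label{known}
\textup{(i)} If $\eta$ is uniform on $[0,2\pi)$ and independent of the $\gamma_j$,
the solutions $\theta$ of $\psi_{k-1}(\theta)\in\eta+2\pi\mathbb Z$ form the
circular $\beta$-ensemble with $k$ points.

\textup{(ii)} For each $t>0$, $\frac12\Psi_{k-1}(2t/k)$ converges in law to
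$\phi_t$, where $(\phi_t)_{t>0}$ is a nonnegative process with $\EE\phi_t=t$ which
solves, for a Brownian motion $W$,
\begin{equation}\label{SDE}
\rmd\phi_t=\rmd t+\sqrt{\frac{2}{\kappa t}}\,\sin\phi_t\,\rmd W_t .
\end{equation}

\textup{(iii)} In the open disc $Y_k$ converges almost surely to a centred Gaussian
field $Y_\infty$ with covariance $-\frac2\kappa\log|1-z\bar z'|$.
\end{proposition}

Averaging over $\eta$ in (i) and using (ii), we get
\begin{equation}\label{tent}
E_\beta(n;s)=\EE\,\Delta(\phi_t/\pi-n),\qquad \Delta(x)=(1-|x|)_+ .
\end{equation}

All exponential moments converge in (ii). Indeed,
$\Psi_{k+1}=\Psi_k+\xi_k+\theta$, where
\begin{equation}\label{xi}
\xi_k=2\im\log(1-\gamma)-2\im\log(1-\gamma\rme^{\rmi\Psi_k})
\end{equation}
and $\gamma=\gamma_k\rme^{\rmi\psi_k(0)}$ has the law of $\gamma_k$ and is
independent of $\cF_k$. In particular $\EE[\xi_k|\cF_k]=0$. The map
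$\psi\mapsto\psi-2\im\log(1-\gamma\rme^{\rmi\psi})$ is increasing and commutes with
the shift by $2\pi$, so $\Psi_k+\xi_k$ stays in the same interval
$[2\pi j,2\pi j+2\pi]$ as $\Psi_k$. If $f\geq\rme^{a\psi}$ interpolates
$\rme^{a\psi}$ linearly between the points of $2\pi\mathbb Z$, it follows that
$\EE f(\Psi_{k+1})\leq\rme^{C_a\theta}\,\EE f(\Psi_k)$. Hence
$\EE\rme^{a\Psi_{k-1}(2t/k)}\leq\rme^{2C_at}$ for every real $a$.

\subsection{Hitting times}

The process $\phi_t-t$ is a martingale starting from $0$. Let $T_n$ be the hitting
time of $\pi n$ by $\phi$; optional stopping gives $\EE T_n=\pi n$. The constant
$\pi n$ solves \eqref{SDE} with the drift removed, so by comparison
$\phi_t\geq\pi n$ if and only if $t\geq T_n$. Optional stopping then yields
\begin{equation}\label{stop}
\EE\big(\epsilon(\phi_t-\pi n)\big)_+=\EE\big(\epsilon(t-T_n)\big)_+,
\qquad \epsilon=\pm1 .
\end{equation}

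\begin{lemma}\label{logconc}
The law of $T_n$ is log-concave.
\end{lemma}
\begin{proof}
Scale the circular ensemble with $k>n$ points to unit density. Let $\#$ be the
number of points in $(0,s)$, and let $X$ be the distance from a uniformly chosen
point to its $n$th successor. The variable $(\#-n)_+$ counts the points which lie
in $(0,s)$ together with their $n$th successor. By stationarity
$\EE(\#-n)_+=\EE(s-X)_+$. By Proposition~\ref{known} and \eqref{stop}, the
left-hand side tends to $\EE(s-T_n/\pi)_+$ for each $s$. Thus $X\to T_n/\pi$ in law.

The joint density of the consecutive gaps is a product of positive powers of sines
of linear forms with values in $(0,\pi)$, so it is log-concave on a simplex.
Log-concavity is preserved by linear maps \cite{P-73} and by weak limits.
\end{proof}

For other uses of this argument in $\beta$-ensembles, see \cite{BK-24}.

\subsection{The initial data}

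Let $\cG_1(v)$ be the limit \eqref{defG} with the factor $j=0$, which equals
$\sinh(v/2)/(v/2)$, left out.

\begin{proposition}\label{init}
For each real $v$, as $t\to\infty$,
\[
\log\EE\,\rme^{v\phi_t/\pi}
=\frac{vt}{\pi}+\frac{v^2}{2\pi^2\kappa}\log2t+2\log\cG_1(v)+o(1).
\]
\end{proposition}

This is a formula of Fisher--Hartwig type, and for a fixed arc the statement proved
in Steps 1 and 2 below belongs to the subject of \cite{CMNN-26}. The idea of
identifying the martingales $M_k^a$ with a multiplicative chaos is from
\cite{CN-19,LN-24}. We give a full proof because we need shrinking arcs.

\begin{proof}
Put $a=v/2\pi$. The increments of $Y_k(1)$ are independent, and
$\EE|\gamma_j|^{2l}=l!/(b+1)_l$. The Gauss summation formula gives
\[
c_k\equiv\EE\rme^{aY_k(1)}=\prod_{j=1}^k
\frac{\Gamma(1+\kappa j)^2}{\Gamma(1+\kappa j+\rmi a)\Gamma(1+\kappa j-\rmi a)}
\sim\cG_1(v)k^{a^2/\kappa}.
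\]
Let $M_k^a(\theta)=\rme^{aY_k(\rme^{\rmi\theta})}/c_k$,
$\Pi_k=M_k^a(\theta)M_k^{-a}(0)$, and $R_k(\theta)=\EE\Pi_k$.

\emph{Step 1: convergence of $R_k$.} Let $0<\theta<\pi$. Expand the bounded function
$\rme^{x\xi_k}$ of $\gamma$, see \eqref{xi}, to third order. By rotation invariance,
locally uniformly in $x\in\mathbb C$,
\[
\EE[\rme^{x\xi_k}|\cF_k]=1+\frac{2x^2}{\kappa k}(1-\cos\Psi_k)+O(k^{-2}).
\]
Also $c_{k+1}/c_k=1+a^2/\kappa k+O(k^{-2})$. With
$J_k^\pm=\EE\,\Pi_k\rme^{\pm\rmi\Psi_k}$ we obtain
\[
R_{k+1}-R_k=-\frac{a^2}{\kappa k}(J_k^++J_k^-)+O\Big(\frac{\EE|\Pi_k|}{k^2}\Big),
\qquad
J_{k+1}^\pm=\rme^{\pm\rmi\theta}J_k^\pm+O\Big(\frac{\EE|\Pi_k|}{k}\Big).
\]
Therefore the sequence
$R_k+\frac{a^2}{\kappa k}\sum_\pm J_k^\pm/(\rme^{\pm\rmi\theta}-1)$ has increments
$O(\EE|\Pi_k|/k^2\theta)$, and it differs from $R_k$ by $O(\EE|\Pi_k|/k\theta)$. For
real $a$ we have $\EE|\Pi_k|=R_k$, so there is a continuous function $R$ with
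\begin{equation}\label{Rk}
R_k(\theta)=R(\theta)\big(1+O(1/k\theta)\big),\qquad k\theta\geq C_a,
\end{equation}
uniformly in $\theta$. For fixed $\theta$ and $|\im a|<1$ this implies
$\EE|\Pi_k|=O(k^{2(\im a)^2/\kappa})$. The increments are then summable for $a$ in a
strip around the real axis. So $R(\theta)$ is real analytic in $a$.

\emph{Step 2: the limit is $R(\theta)=|1-\rme^{\rmi\theta}|^{2a^2/\kappa}$.} By
analyticity we may assume $2a^2<\kappa$. Let $N_r^a(\theta)$ be
$\rme^{aY_\infty(r\rme^{\rmi\theta})}$ divided by its mean. We claim that for fixed $k$
\begin{equation}\label{cond}
\EE[N_r^a(\theta)|\cF_k]\to M_k^a(\theta)\quad\text{boundedly as }r\to1 .
\end{equation}

Fix $z=r\rme^{\rmi\theta}$ and run \eqref{Szego} from an arbitrary value $Q_k=q$.
By induction, $\prod_{j=k}^{l-1}(1-\gamma_jQ_j)$ and its product with $Q_l$ are affine
in $q$, and the former has no zeros in $|q|\leq1$. Hence
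\[
Y_l-Y_k=X_l-2\im\log(1+\alpha_lq),\qquad |\alpha_l|<1,
\]
where $(X_l,\alpha_l)$ is independent of $\cF_k$. Let $h_l(q)$ be the mean of the
exponential of $a$ times this expression. The substitution
$(q,\gamma_j)\mapsto(\rme^{\rmi x}q,\rme^{-\rmi x}\gamma_j)$ shows that $h_l$ depends
only on $|q|$. Averaging over the argument of $q$, we find
\[
h_l(q)=\EE\big[\rme^{aX_l}f(|\alpha_lq|)\big],\qquad
f(y)=\int_0^{2\pi}\rme^{-2a\im\log(1+y\rme^{\rmi x})}\frac{\rmd x}{2\pi}.
\]
The function $\log f$ is continuous on $[0,1]$. If $\varpi$ is its modulus of
continuity, then
\begin{equation}\label{modulus}
\Big|\log\EE[\rme^{aY_l(z)}|\cF_k]-aY_k(z)-\log h_l(1)\Big|\leq\varpi(1-|Q_k(z)|).
\end{equation}

With $X=\limsup X_l$ we have $|Y_\infty-Y_k-X|\leq\pi$. Since
$\EE\rme^{xX}\EE\rme^{-xX}\geq1$ and $\EE\rme^{-xY_k}\geq1$, it follows that
$\EE\rme^{xY_k}\leq\rme^{2\pi|x|}\EE\rme^{xY_\infty}\EE\rme^{-xY_\infty}$ for all $k$
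and real $x$. So $\rme^{aY_l(z)}$ converges in $L^1$. Divide the conditional
expectation in \eqref{modulus} by its mean, which removes $h_l(1)$, and let
$l\to\infty$. Since $|Y_k|\leq\pi k$ and $|Q_k(z)|\to1$ as $r\to1$, we get
\eqref{cond}.

By Proposition~\ref{known}(iii),
$\EE N_r^a(\theta)N_{r'}^{\pm a}(\theta')
=|1-rr'\rme^{\rmi(\theta-\theta')}|^{\mp2a^2/\kappa}$. As $2a^2<\kappa$, for
continuous $f_\pm$ the integrals $\int f_\pm N_r^{\pm a}\,\rmd\theta$ converge in
$L^2$ to some limits $I_\pm$. By \eqref{cond},
$\int f_\pm M_k^{\pm a}\,\rmd\theta=\EE[I_\pm|\cF_k]$, which tends to $I_\pm$ in
$L^2$. Consequently
\[
\iint f_+(\theta)f_-(\theta')R_k(\theta-\theta')\to\EE I_+I_-
=\iint f_+(\theta)f_-(\theta')|1-\rme^{\rmi(\theta-\theta')}|^{2a^2/\kappa}.
\]
Taking $f_\pm$ with small disjoint supports identifies $R$.

\emph{Step 3.} We have
$\EE\rme^{a(\Psi_{k-1}-k\theta)}=c_{k-1}^2R_{k-1}(\theta)$. Put $\theta=2t/k$ and let
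$k\to\infty$. By \eqref{Rk},
$\EE\rme^{2a(\phi_t-t)}=\cG_1(v)^2(2t)^{2a^2/\kappa}(1+O(1/t))$.
\end{proof}

\section{Asymptotic solution of the Kolmogorov equation}\label{Sec:3}

From now on a prime denotes $\partial_\phi$, and $w=\sin^2\phi$. By \eqref{SDE},
$\rme^{S(\phi_t,t)}$ is a local martingale if
\begin{equation}\label{PDE}
\cR\equiv S_t+S'+\frac{w}{\kappa t}\big(S''+S'^2\big)
\end{equation}
vanishes. We construct an approximate solution with
$S(\phi+\pi,t)=S(\phi,t)+v$, with an error estimate uniform in $v$. The equation
determines only the $t$-derivative of $S(0,t)$, and the integration constant comes
from Proposition~\ref{init}.

\subsection{The leading term}

Write $\mb=1-m$, $D=\sqrt{1-mw}$, and $\rho=B/K$. We use the standard relations
\[
\frac{\rmd B}{\rmd m}=\frac K2,\quad
\frac{\rmd K}{\rmd m}=\frac{B}{2m\mb},\quad
\frac{\rmd\tilde B}{\rmd m}=-\frac{\tilde K}{2},\quad
\frac{\rmd\tilde K}{\rmd m}=-\frac{\tilde B}{2m\mb},\quad
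K\tilde B+B\tilde K=\frac\pi2,
\]
and, as $m\to0$,
\begin{equation}\label{smallm}
B=\frac{\pi m}{4}\Big(1+\frac m8+O(m^2)\Big),\quad
\tilde B=1-\frac m4\Big(\log\frac{16}{|m|}+1\Big)+O(m^2\log|m|).
\end{equation}
By \eqref{defm}, $m_t=-2\rho/t$ and $m_v=-2/\kappa tK$. Put
\[
p=-\frac{\kappa tm}{2(1+D)},\qquad S_0=\int_0^\phi p\,\rmd\phi,\qquad
H=-\frac{\kappa tm}{4}.
\]
Then
\begin{equation}\label{eikonal}
p+\frac{w}{\kappa t}p^2=H,\qquad 1+\frac{2w}{\kappa t}p=D,\qquad
\partial_mp=-\frac{\kappa t}{4D}.
\end{equation}
The last relation gives $\int_0^\pi p\,\rmd\phi=v$, and also
\[
u\equiv\partial_vS_0=\frac{1}{2K}\int_0^\phi\frac{\rmd\phi}{D}.
\]
Thus $u$ increases with $\phi$, and $u=n$ at $\phi=\pi n$.

Next define
\begin{gather*}
G=F-2\log\frac{\sinh(v/2)}{v/2}=F_0+\omega(v),\\
\omega(v)=2\log\cG_1(v)
+\frac{v^2}{2\pi^2\kappa}\Big(\log\frac{|v|}{2\pi\kappa}-\frac32\Big),
\end{gather*}
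and put $\nn=t\tilde B/\pi$, $V=G_{vv}$. Differentiation gives
\begin{equation}\label{Gder}
\begin{gathered}
G_t=H,\qquad G_v=\nn+\omega_v,\qquad \nn_t=\frac1{2K},\\
V=\frac{\tilde K}{\pi\kappa K}+\omega_{vv},\qquad
V_v=\frac{1}{2\kappa^2tm\mb K^3}+\omega_{vvv}.
\end{gathered}
\end{equation}
At fixed $v$ and $t\to\infty$, \eqref{smallm} yields
$F_0=\frac{vt}\pi+\frac{v^2}{2\pi^2\kappa}(\log\frac{4\pi\kappa t}{|v|}+\frac32)+o(1)$.
Since $H/t$ is an analytic function of $v/t$, integration of $G_t=H$ from infinity
shows that
\begin{equation}\label{Ginf}
G=\frac{vt}{\pi}+\frac{v^2}{2\pi^2\kappa}\log2t+2\log\cG_1(v)
+\frac{v^3}{t}\,\Upsilon\Big(\frac vt\Big),
\end{equation}
with $\Upsilon$ analytic on $(-\kappa,\infty)$. So $G$ is the primitive of $H$ that
matches the initial data. In Appendix~\ref{AppB} we show that, as $|v|\to\infty$,
\begin{equation}\label{omega}
\omega(v)=-\frac{\kappa+1}{2\kappa}|v|
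+\Big(1+\frac\lambda3\Big)\log\frac{|v|}{2\pi}+4\zeta_\kappa'(0)+O(|v|^{-1}),
\end{equation}
and that this expansion may be differentiated. In particular $\omega_v$ is bounded
on $\mathbb R$.

\subsection{A class of coefficients}

To obtain estimates that survive the limits $m\to1$ and $m\to-\infty$, put
\[
\mu=\sqrt{2-m},\qquad \nu=t\mb/\mu,\qquad L=1+|\log\mb| .
\]
The behaviour of the elliptic integrals in these limits gives $\mu K\asymp L$ and
$\nu\asymp\nn$. Our large parameter is $\nu$. As $t$ increases at fixed $v$, $m$
tends monotonically to $0$, so $L$ does not increase. Moreover
$\mu\,\rmd t=2\mu K\,\rmd\nn$. Hence
\begin{equation}\label{integral}
\int_t^\infty\mu L^C\nu^{-j-1}\,\rmd t=O(L^{C+1}\nu^{-j}),\qquad j\geq1 .
\end{equation}

Let $\delta_1=\mu^{-1}D\,\partial_\phi$ and $\delta_2=\mb\,\partial_m$. Let $\cA$ be
the algebra of smooth functions $f(\phi,m)$, $\pi$-periodic in $\phi$, such that $f$
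and each of its iterated derivatives by $\delta_1,\delta_2$ is $O(L^C)$ for some
$C$. Write
\[
\langle f\rangle=\frac1{2K}\int_0^\pi f\,\frac{\rmd\phi}{D}.
\]

\begin{lemma}\label{class}
\textup{(i)} The algebra $\cA$ contains $D/\mu$, $1/(1+D)$, $m/\mu^2$, $\rho/\mu^2$,
$(\mu K)^{\pm1}$, $\delta_2u$, and the logarithms of $D$, $1+D$, $\mu$, $\mb$, $K$,
and $B/m$.

\textup{(ii)} If $f\in\cA$, then $\langle f\rangle\in\cA$, and the solution of
$\delta_1y=f-\langle f\rangle$ that vanishes at $\phi=0$ lies in $\cA$.

\textup{(iii)} The operators $\mu^{-1}\partial_t$, $\partial_v$, and
$\frac{w}{\mu t}\partial_\phi^2$ map $\nu^{-j}\cA$ into $\nu^{-j-1}\cA$. Also
$\frac{w}{\mu t}f_1'f_2'\in\nu^{-1}\cA$ for $f_1,f_2\in\cA$.
\end{lemma}
\begin{proof}
We have
\begin{equation}\label{Dode}
D'^2+D^2+\mb D^{-2}=\mu^2,\qquad DD''=\mb D^{-2}-D^2 .
\end{equation}
Define $\vartheta$ by $\tan\vartheta=\sqrt{\mb}\tan\phi$, so that
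$\sin^2\vartheta=\mb w/D^2$. The functions
\[
\rme^{\pm2\rmi\phi},\quad \rme^{\pm2\rmi\vartheta},\quad \frac D\mu,\quad
\frac{D'}{\mu},\quad \frac{\sqrt{\mb}}{\mu D},\quad \frac1{1+D},\quad \frac1\mu
\]
are bounded by $1$. The polynomials in them are stable under $\delta_1$ and
$\delta_2$. This follows from \eqref{Dode} and the formulas
\begin{gather*}
\delta_1\phi=\frac D\mu,\quad \delta_1\vartheta=\frac{\sqrt{\mb}}{\mu D},\quad
\delta_1\log D=\frac{D'}{\mu},\quad
[\delta_2,\delta_1]=\Big(\delta_2\log\frac D\mu\Big)\delta_1,\\
\delta_2\vartheta=-\tfrac14\sin2\vartheta,\quad
\delta_2\log D=-\tfrac12\sin^2\vartheta,\quad
\delta_2\log\mu=\tfrac12(\mu^{-2}-1).
\end{gather*}
So these functions lie in $\cA$.

For $0\leq\phi\leq\pi$ the integral $If=\int_0^\phi f\mu\,\rmd\phi/D$ satisfies
\[
|If|\leq2\mu K\sup|f|,\qquad \delta_1If=f,\qquad
\delta_2If=I\big(\delta_2f+f\delta_2\log(\mu/D)\big).
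\]
Thus $\mu K$ and $\mu B/m$ lie in $\cA$. Both are at least $\pi/4$, so their
reciprocals and logarithms lie in $\cA$ too. This gives (ii). It also gives (i),
because $\rho=\langle D^2\rangle-\mb$ and $u=I1/2\mu K$.

Finally, on functions of $(\phi,m)$,
\[
\frac{\partial_t}{\mu}=-\frac{2\rho}{\mu^2\nu}\delta_2,\qquad
\partial_v=-\frac{2}{\kappa\mu K\nu}\delta_2,\qquad
\frac{w}{\mu t}\partial_\phi^2
=\frac{\sin^2\vartheta}{\nu}\Big(\delta_1^2-\frac{D'}{\mu}\delta_1\Big).
\]
Also $1/\mu t=(1-\mu^{-2})/\nu$ and
$\frac w{\mu t}f_1'f_2'=\nu^{-1}\sin^2\vartheta\,\delta_1f_1\,\delta_1f_2$. This
proves (iii).
\end{proof}

\subsection{The correction terms}

The function $Z=\kappa^{-1}\partial_tS_0$ is odd and $\pi$-periodic, and
\begin{equation}\label{Zprime}
2DZ'=\rho-\frac{mD}{1+D}.
\end{equation}
By Lemma~\ref{class}, $Z\in\mu\cA$. The first correction is
\[
S_1=P+\kappa U,\qquad P=\log\frac{1+D}{2\sqrt D},\qquad
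U=-\int_0^\phi\frac{Z}{D}\,\rmd\phi .
\]
It belongs to $\cA$, since $\langle Z\rangle=0$, and it satisfies
\begin{equation}\label{first}
DS_1'+\partial_tS_0+\frac{w}{\kappa t}p'=0 .
\end{equation}
The terms of \eqref{PDE} that remain are
\[
\cR_1=\partial_tS_1+\frac{w}{\kappa t}(S_1''+S_1'^2)\in\mu\nu^{-1}\cA .
\]
Their mean can be integrated in closed form, as we check in Appendix~\ref{AppA}.

\begin{lemma}\label{mean}
One has $\langle\cR_1\rangle=\partial_tg$, where
\[
g=\frac12\log\frac{2K}{\pi}+\Big(1+\frac\lambda3\Big)\log\frac{\pi m}{4B}
-\frac{\lambda}{24}\log\mb\in\cA .
\]
\end{lemma}

Define $S_2\in\nu^{-1}\cA$ by $DS_2'=\langle\cR_1\rangle-\cR_1$ and
$S_2|_{\phi=0}=0$, and set
\[
S=S_0+S_1+S_2-G-g .
\]
By \eqref{eikonal}, \eqref{first}, and the two lemmas,
\begin{equation}\label{resid}
\cR=\partial_tS_2+\frac{w}{\kappa t}\big(S_2''+2S_1'S_2'+S_2'^2\big)
\in\mu\nu^{-2}\cA .
\end{equation}
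Furthermore,
\begin{equation}\label{Sprop}
S|_{\phi=\pi n}=vn-G-g,\qquad S_v-u+G_v\in\nu^{-1}\cA,\qquad
S_{vv}+V\in\nu^{-1}\cA .
\end{equation}
Here and below we work in the region $\nu\geq c>0$, and $\nu^{-j}\cA$ is understood
to include finite sums of terms with higher powers of $1/\nu$.

\begin{proposition}\label{mass}
There is a constant $C$ such that $|\log\EE\,\rme^{S(\phi_t,t)}|\leq CL^C/\nu$ for all
$t>0$ and $v>-\kappa t$ with $\nu\geq1$.
\end{proposition}
\begin{proof}
Fix $v$ and an admissible time $t_0$. By It\^o's formula,
\begin{equation}\label{mart}
\exp\Big\{S(\phi_t,t)-\int_{t_0}^t\cR(\phi_r,r)\,\rmd r\Big\},\qquad t\geq t_0,
\end{equation}
is a martingale, since it is integrable at $t_0$ and $S'$ is bounded on compact time
intervals. By \eqref{resid} and \eqref{integral}, the oscillation of
$\log\EE\rme^{S}$ over $[t_0,\infty)$ is $O(L^C/\nu)$, with $L$ and $\nu$ taken at
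$t_0$.

As $t\to\infty$ we have $m=O(1/t)$, and $S_0-v\phi/\pi$, $S_1$, $S_2$, and $g$ tend
to $0$ uniformly in $\phi$. Hence $\log\EE\rme^S\to0$, by Proposition~\ref{init} and
\eqref{Ginf}.
\end{proof}

Proposition~\ref{init} was used only at fixed $v$, yet the conclusion is uniform in
$v$. This is the gain from taking the initial data at the singular point.

\section{Asymptotics of the counting probabilities}\label{Sec:4}

Proposition~\ref{mass} is a kind of Laplace transform, which we now invert. We first
show that after a change of measure the angle $u$ is nearly Gaussian, and then use
log-concavity to pass to pointwise values. A change of measure with an elliptic
drift also underlies \cite{HV-15}.

In Sects.~\ref{Sec:tilt} and \ref{Sec:inv} we consider a sequence of pairs $(t_1,v)$
such that, for some fixed $A\geq1$,
\begin{equation}\label{hyp}
N\equiv\nn(t_1,v)\to\infty,\qquad L(t_1,v)\leq A\log N .
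\end{equation}
Positive constants $c,C$ depend only on $\beta$ and $A$. We write
$V_i=V(t_i,v)$.

\subsection{The change of measure}\label{Sec:tilt}

From $\pi/4\leq\mu B/m\leq\mu K$ we get
\begin{equation}\label{vnu}
c\,|m|/\mb\leq|v|/\nu\leq CL\,|m|/\mb .
\end{equation}
We also have, for $\nu\geq1$,
\begin{equation}\label{third}
V_v=O\big((1+|v|)^{-1}+\nu^{-1}\big).
\end{equation}
For $|m|\geq\frac12$ this is immediate from \eqref{Gder}, \eqref{omega}, and
\eqref{vnu}. For $|m|\leq\frac12$ the first term of $V_v$ in \eqref{Gder} equals
$-1/\pi^2\kappa v+O(1/t)$, and its pole cancels that of $\omega_{vvv}$.

\begin{lemma}\label{var}
For large $N$ one has $c/\log N\leq V_1\leq C\log N$, and $V_1\geq c\log N$ if
$|v|\leq N^{2/3}$. There is a time $t_0<t_1$ with
\[
\nu(t_0,v)\geq N^{1/2},\qquad L(t_0,v)\leq C\log N,\qquad 0\leq V_0\leq(1-c)V_1 .
\]
\end{lemma}
\begin{proof}
The ratio $\tau=\tilde K/K$ has derivative $-\pi/4m\mb K^2$. It equals
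$-\frac1\pi\log|m|+O(1)$ near $m=0$, and $\tau\sim\pi/L$ as $m\to1$ or
$m\to-\infty$.

Let $|v|\leq N^{2/3}$. Then $m(t_1,v)\to0$ by \eqref{vnu}, so $t_1\asymp N$. For
$t\geq N^{3/4}$, \eqref{Gder} gives
$V=\frac1{\pi^2\kappa}\log\frac{t}{1+|v|}+O(1)$. We take $t_0=N^{3/4}$.

Let $|v|>N^{2/3}$. Then $V=\tau/\pi\kappa+O(N^{-4/3})$, and the bounds on $V_1$
follow from \eqref{hyp} and \eqref{vnu}. Choose $t_0$ so that $\tau$ at $t_0$ is
$1-\frac1{5A}$ times its value at $t_1$. Then $L(t_0,v)\leq C\log N$. If
$\mb\geq N^{-1/7}$ at $t_0$, then \eqref{vnu} gives
$\nu(t_0,v)\geq cN^{2/3-1/7}/\log N\geq N^{1/2}$. Otherwise $m\to1$ at both times,
$\nu\asymp|v|\rme^{-L}$, and $L(t_0,v)\leq(1+\frac2{5A})L(t_1,v)$. Hence
$\nu(t_0,v)\geq cN^{3/5}$.
\end{proof}

Let $J=\{t:|\nn(t,v)-N|\leq N^{1/2}\}$. The operator $\rmd/\rmd\nn=2K\partial_t$
sends $\log K$, $\log\mu$, and $g$ into $\nu^{-1}\cA$. The same holds for $V$,
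because $2KV_t=-\partial_v\log K$. So on $J$ these four functions vary by
$O(N^{-1/2}\log^CN)$. In particular $t_0$ lies to the left of $J$.

Let $\QQ$ be the probability measure whose density is the martingale \eqref{mart} at
time $\max J$, divided by its mean. By Proposition~\ref{mass} and \eqref{integral},
on the events determined by a stopping time $T\in[t_0,\max J]$,
\begin{equation}\label{dens}
\frac{\rmd\QQ}{\rmd\mathbb P}=(1+o(1))\,\rme^{S(\phi_T,T)},
\end{equation}
with a deterministic bound on $o(1)$. Write $u(t)=u(\phi_t,m(t,v))$.

\begin{lemma}\label{gauss}
There is a random variable $X$ such that the density of $X/\sqrt{V_1}$ under $\QQ$
tends uniformly to the standard Gaussian density and, uniformly in $t\in J$ and
$x\in\mathbb R$,
\[
\QQ\big(u(t)\geq x\big)=\QQ\big(X\geq x-G_v(t,v)\big)+O(N^{-1/7}).
\]
\end{lemma}
\begin{proof}
Put $\Theta(t)=S_v(\phi_t,t)$. Fix $y\in\mathbb R$ and let
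$\xi=y/\sqrt{V_1}=O(\sqrt{\log N})$. Since $\partial_v\log\mb=O(1/\nu)$, the shift of
$v$ by $\xi$ at time $t_0$ changes $\mb$, $\nu$, and $L$ by factors $1+o(1)$. By
\eqref{third}, $\xi^3V_v\to0$ along this shift: either $|v|>N^{2/3}$, or $\xi\to0$
by Lemma~\ref{var}. Taylor's formula and \eqref{Sprop} give, at time $t_0$ and
uniformly in $\phi$,
\[
\xi S_v=S|_{v+\xi}-S|_v+\tfrac12\xi^2V_0+o(1).
\]
Applying Proposition~\ref{mass} at $v$ and at $v+\xi$, we obtain
\begin{equation}\label{laplace}
\EE_\QQ\,\rme^{y\Theta(t_0)/\sqrt{V_1}}=\rme^{y^2V_0/2V_1}(1+o(1)).
\end{equation}

After time $t_0$, by the Girsanov theorem, the generator under $\QQ$ is
\[
\mathcal L=\partial_t+\Big(1+\frac{2w}{\kappa t}S'\Big)\partial_\phi
+\frac w{\kappa t}\partial_\phi^2 .
\]
Differentiating \eqref{PDE} in $v$ gives
\[
\mathcal LS_v=\cR_v,\qquad
\mathcal LS_{vv}+\frac{2w}{\kappa t}(S_v')^2=\cR_{vv}.
\]
Let $M$ and $\tilde M$ be the martingale parts of $S_v(\phi_t,t)$ and
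$S_{vv}(\phi_t,t)$, started at $t_0$, and let brackets denote quadratic variation.
Since $\rmd[M]=\frac{2w}{\kappa t}(S_v')^2\rmd t$, these identities, \eqref{Sprop},
and \eqref{integral} show that, with $\varepsilon=N^{-1/2}\log^CN$,
\[
\Theta(t)=\Theta(t_0)+M(t)+O(\varepsilon),\qquad
[M](t)=V(t,v)-V_0+\tilde M(t)+O(\varepsilon).
\]
Moreover $\frac{2w}{\kappa t}(S_{vv}')^2\in\mu\nu^{-3}\cA$, so
$[\tilde M]=O(\varepsilon^2)$. All these bounds are deterministic. Thus, outside an
event of probability $O(1/N)$, we have $|[M](t)-(V_1-V_0)|\leq N^{-2/5}$ for all
$t\in J$.

Enlarging the space if necessary, write $M=\tilde W([M])$ with a Brownian motion
$\tilde W$ independent of $\phi_{t_0}$, and put
\[
X=\Theta(t_0)+\tilde W(V_1-V_0).
\]
By \eqref{Sprop} and the Gaussian bound for the maximum of a Brownian motion,
$u(t)=G_v(t,v)+X+O(N^{-1/6})$ on $J$ with probability $1-O(1/N)$. The density of $X$
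is $O(\sqrt{\log N})$, which gives the second assertion.

Along any subsequence with $V_0/V_1\to r$, \eqref{laplace} shows that
$\Theta(t_0)/\sqrt{V_1}$ tends in law to a centred Gaussian of variance $r$. Here
$r\leq1-c$. Convolution with a Gaussian of variance tending to $1-r>0$ turns weak
convergence into uniform convergence of densities.
\end{proof}

\subsection{Inversion}\label{Sec:inv}

Below, functions written without arguments are evaluated at $(t_1,v)$, and
$h=2KN^{-1/10}$.

\begin{proposition}\label{spacing}
Assume \eqref{hyp} and $n-G_v=o(\sqrt V)$. For large $N$ the variable $T_n$ has a
log-concave density $f_n$, and locally uniformly in $x\in\mathbb R$,
\[
f_n(t_1+xh)\sim\frac{\rme^{G+g-vn}}{2K\sqrt{2\pi V}}\,\rme^{Hhx}.
\]
\end{proposition}
\begin{proof}
Fix $x<y$ and let $I=(t_1+xh,t_1+yh]\subset J$. By \eqref{Gder}, $G_v(t,v)$ increases
over $I$ by $(y-x)N^{-1/10}(1+o(1))$. Since $T_n\leq t$ is equivalent to
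$u(t)\geq n$, Lemma~\ref{gauss} gives
\[
\QQ(T_n\in I)\sim\frac{(y-x)h}{2K\sqrt{2\pi V}}.
\]
In particular $T_n$ is not constant, so by Lemma~\ref{logconc} it has a log-concave
density.

We have $H_t=\frac\kappa4(2\rho-m)=O(\mu^2)$ and $\mu h\to0$. Hence on $I$ the
density \eqref{dens} at time $T_n=t$ is $(1+o(1))\rme^{vn-G-g-H(t-t_1)}$. So the
ratio of the two sides in the statement is a log-concave function of $x$ whose mean
over each fixed interval tends to $1$.

Such functions tend to $1$ locally uniformly. Indeed, each interval contains a point
where the value is $1+o(1)$, and a concave function that is $o(1)$ at two
separated points on each side of a bounded interval is $o(1)$ on that interval.
\end{proof}

\begin{proposition}\label{count}
Assume \eqref{hyp} and $n-F_v=o(\sqrt V)$. Then $F_{vv}\sim V$ and
\[
E_\beta(n;t_1/\pi)\sim\frac{\Lambda(m)}{\sqrt{2\pi V}}\,\rme^{F-vn}.
\]
\end{proposition}
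\begin{proof}
By Lemma~\ref{var}, $F_{vv}-V=O(1/(1+v^2))=o(V)$. Passing to subsequences, we
distinguish two cases.

\emph{Case $|v|\leq N^{1/10}$.} Here $m=O(N^{-9/10})$, $V\asymp\log N$, and
$\Lambda\to1$. Uniformly in $\phi$, we have $S=v\phi/\pi-G+o(1)$ and
$u=\phi/\pi+O(m)$. By \eqref{tent} and \eqref{dens},
\[
E_\beta(n;t_1/\pi)\sim\rme^{G-vn}\,\EE_\QQ\,k(\phi_{t_1}/\pi-n),\qquad
k(x)=\Delta(x)\rme^{-vx}.
\]
The integral of $k$ is $(2\sinh(v/2)/v)^2=\rme^{F-G}$, and its total variation is
at most $C(1+|v|)$ times this integral. By Lemma~\ref{gauss}, the distribution
functions of $\phi_{t_1}/\pi$ and $G_v+X$ differ by $O(N^{-1/7})$. Since
$F_v-G_v=O(1)$, it follows that
\[
\EE_\QQ\,k(\phi_{t_1}/\pi-n)
=\rme^{F-G}\Big(\frac{1+o(1)}{\sqrt{2\pi V}}+O(N^{1/10-1/7})\Big).
\]

\emph{Case $|v|>N^{1/10}$.} Let $\epsilon=\sgn v=\sgn H$, and let $e_j$ be the
quantity \eqref{stop} with $n=j$ and $t=t_1$. By \eqref{tent},
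\begin{equation}\label{second}
\pi E_\beta(n;t_1/\pi)=e_{n-\epsilon}-2e_n+e_{n+\epsilon},\qquad
0\leq e_{n+\epsilon}\leq e_n .
\end{equation}
Since $F_v=G_v+\epsilon+O(1/v)$, Proposition~\ref{spacing} applies to $n-\epsilon$.
Write
$f_{n-\epsilon}(t_1+xh)=f_{n-\epsilon}(t_1)\rme^{Hhx}\tilde f(x)$. Then
$\tilde f\to1$ locally uniformly, and $\tilde f(x)\leq\rme^{o(1)(1+|x|)}$ on
$\mathbb R$ by log-concavity. Also $2K|H|\geq|v|/2$, so $|H|h\geq\frac12$. By
dominated convergence,
\[
e_{n-\epsilon}=\frac{f_{n-\epsilon}(t_1)}{H^2}
\int_0^\infty y\,\rme^{-y}\tilde f\Big(-\frac{y}{Hh}\Big)\rmd y
\sim\frac{\rme^{G+g-vn+|v|}}{2KH^2\sqrt{2\pi V}}.
\]

The function $S_0$ is monotone in $\phi$ and gains $v$ over each period. Therefore
$(\epsilon(\phi-\pi n))_+\leq\pi\rme^{S_0-vn}$, and Proposition~\ref{mass} gives
$e_n\leq\rme^{G-vn+O(\log^CN)}$. As $KH^2\sqrt V\leq N^C$ and $|v|>N^{1/10}$, the
first term in \eqref{second} dominates. It remains to note that
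$\rme^{G+|v|}\sim v^2\rme^F$, and that $v/H=4B/m$ implies
$v^2\rme^g/2\pi KH^2=\Lambda(m)$.
\end{proof}

\subsection{The uniform formula and its two regimes}

\begin{proof}[Proof of Theorem~\ref{Th3}]
We have $F_v=s\tilde B(m)+O(1)$ uniformly in $v$, and $\tilde B$ takes all positive
values. So a root exists for large $n$. At any root $N=n+O(1)$, and
$\mb/\mu\asymp n/s$ gives $L=O(\log n)$. Thus \eqref{hyp} holds with $t_1=t$ and a
larger $A$, and Proposition~\ref{count} applies. It gives the formula. It also shows
that $F_{vv}>0$ at every root, so the root is unique.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th1}]
Define $v$ by \eqref{defm}. Then $N=\hat n$, and \eqref{hyp} holds as above. If $v$
were bounded along a subsequence, \eqref{vnu} and \eqref{smallm} would give
$n-s=O(\log n)$. Hence $|v|\to\infty$, and $\sgn v=\sgn(n-s)$. By \eqref{omega},
\[
F=F_0+\frac{\kappa-1}{2\kappa}|v|
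+\Big(\frac\lambda3-1\Big)\log\frac{|v|}{2\pi}
+4\zeta_\kappa'(0)-2\log2\pi+O(|v|^{-1}),
\]
and $F_v=n+O(1/v)$. Lemma~\ref{var} shows that $v^2V\to\infty$. So
Proposition~\ref{count} applies, and $V\sim\tilde K/\pi\kappa K$. Now \eqref{fluid}
follows from
\[
F_0-v\hat n=-\frac{\kappa t^2}{8}\Big(m-\frac4\pi B\tilde B\Big),\qquad
\frac{|v|}{2\pi}\cdot\frac{\pi m}{4B}=\frac{\kappa t|m|}{8}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th2}]
Take $v=(n-s)/\sigma^2$, which is bounded. Then $m\to0$, and \eqref{Ginf} gives
\[
F=vs+\tfrac12v^2\sigma^2+2\log\cG(v)+o(1),\qquad F_v=n+O(1),\qquad
V=\sigma^2+O(1).
\]
Proposition~\ref{count} completes the proof.
\end{proof}

\section{Conclusion}

For typical $n$ the constant factor in $E_\beta(n;s)$ is formed at times of order
one, where the diffusion has no small parameter. For atypical $n$ it is formed in a
boundary layer where $\nu$ is of order one. We did not have to analyse either region,
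because the exact data at $t=\infty$, known for all $v$, contain their whole effect.
By the proof of Lemma~\ref{logconc}, Proposition~\ref{spacing} also gives the
asymptotics of the density of the distance from a point to its $n$th successor.

Our theorems do not cover bounded $n$, or lengths $s$ outside every polynomial
range in $n$, and we have not estimated the rate at which the relative error decays.
The counterparts of \eqref{DFS} at the soft and hard edges, conjectured by Forrester
and Witte (see \cite[Sect.~2.3]{F-12}), are also not treated here.

\appendix

\section{Proof of Lemma~\ref{mean}}\label{AppA}

By continuity we may assume $m\neq0$. We have
$t\langle\cR_1\rangle=\kappa^{-1}h_-+h_0+\kappa h_+$, where
\begin{gather*}
h_-=\langle w(P''+P'^2)\rangle,\qquad
h_0=\langle w(U''+2P'U')-2\rho\,\partial_mP\rangle,\\
h_+=\langle wU'^2-2\rho\,\partial_mU\rangle .
\end{gather*}
Put $e=\langle D^2\rangle=\rho+\mb$. From \eqref{Dode} and
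$\langle D(D^jD')'\rangle=0$ for $j=0,2,-2$ we get
\begin{equation}\label{moments}
\mb\langle D^{-2}\rangle=e,\qquad
\langle D^4\rangle=\mb^2\langle D^{-4}\rangle=\tfrac13\big(2(1+\mb)e-\mb\big).
\end{equation}
We also use
\[
w=\frac{1-D^2}{m},\quad \Big(\frac wD\Big)'=-\frac{1+D^{-2}}{m}D',\quad
P'=\frac{(D-1)D'}{2D(1+D)},\quad \partial_mD=-\frac{w}{2D}.
\]

\emph{The term $h_-$.} Integration by parts gives
$h_-=-\frac14\langle wD'^2/D^2\rangle$. By \eqref{Dode} and \eqref{moments},
\begin{equation}\label{hminus}
4mh_-=-\big\langle(1-D^2)^2(D^2-\mb)D^{-4}\big\rangle
=\frac{4m}{3}-\frac{8\rho}{3}-\frac{m\rho}{3\mb}.
\end{equation}

\emph{The term $h_0$.} Two integrations by parts give
\[
\langle w(U''+2P'U')\rangle=\frac2m\langle U'D'\rangle=-\frac2m\langle Z'\rangle .
\]
Averaging \eqref{Zprime} shows that $\langle m/(1+D)\rangle=m-\rho$, so this equals
$1-\frac\rho m(1+\langle D^{-1}\rangle)$. Since $\partial_mP=(1-D)^2/4mD^2$, the
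terms with $\langle D^{-1}\rangle$ cancel, and
\[
h_0=1-\frac{2\rho}{m}-\frac{\rho^2}{2m\mb}.
\]

\emph{The term $h_+$.} Let $\chi$ be the Jacobi zeta function, defined by
$D\chi'=D^2-e$ and $\chi|_{\phi=0}=0$. Then
\begin{gather*}
-2Z=\chi+\frac{DD'}{1+D},\qquad
\partial_m\chi=-\frac{\rho\chi+eD'}{2m\mb},\\
\partial_mU=-\frac{1-D}{4mD}+\frac{\chi^2+2\chi D'+1-D^2}{8m\mb}.
\end{gather*}
In each identity both sides vanish at $\phi=0$, and their $\phi$-derivatives agree by
\eqref{Dode} and $\rmd e/\rmd m=-\frac12-\rho^2/2m\mb$. Substitution gives
\begin{multline*}
4mh_+=\Big\langle\frac{\chi^2}{\mb}\Big(\frac{\mb}{D^2}-e\Big)
+2\chi D'\Big(\frac1D-\frac e\mb\Big)\Big\rangle\\
+\Big\langle\frac{(1-D)^2(D^2-\mb)}{D^2}+2\rho\,\frac{1-D}{D}
-\frac{\rho}{\mb}(1-D^2)\Big\rangle .
\end{multline*}
Since $\mb D^{-2}-e=D(\chi+D')'$, two integrations by parts turn the first average into
\[
2\Big\langle\chi D'\Big(\frac1D-\frac{D^2}{\mb}\Big)\Big\rangle
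=\Big\langle(D^2-e)\Big(\frac2D+\frac{D^2}{\mb}\Big)\Big\rangle .
\]
The odd powers of $D$ now cancel, leaving
\[
4mh_+=\frac{\langle D^4\rangle-e^2-\rho(1-e)}{\mb}+m-2\rho .
\]
By \eqref{moments} this coincides with \eqref{hminus}. Altogether,
\[
t\langle\cR_1\rangle=-\frac{\rho^2}{2m\mb}
+\Big(1+\frac\lambda3\Big)\Big(1-\frac{2\rho}{m}\Big)-\frac{\lambda\rho}{12\mb}
=-2\rho\,\frac{\rmd g}{\rmd m}=t\,\partial_tg .
\]

\section{The function $\cG_1$ for large argument}\label{AppB}

Let $a=|v|/2\pi$. The $j$th factor in \eqref{defG} equals
$\prod_{l\geq1}(1+a^2/(l+\kappa j)^2)$. The Mellin representation of
$\log(1+y^2)-y^2$ therefore gives
\[
\log\cG_1(v)=C_0a^2+\frac1{2\pi\rmi}\int_{\re z=3}
\frac{\pi\zeta_\kappa(z)a^z}{z\sin(\pi z/2)}\,\rmd z,
\]
where
$C_0=\lim_k\big(\sum_{j=1}^k\sum_{l\geq1}(l+\kappa j)^{-2}-\kappa^{-1}\log k\big)$.

The function $\zeta_\kappa$ grows polynomially in vertical strips, and its only poles
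are at $z=1,2$. The product $\Gamma(z)\zeta_\kappa(z)$ is the Mellin transform of
\[
\frac{1}{(\rme^x-1)(\rme^{\kappa x}-1)}
=\frac1{\kappa x^2}-\frac{\kappa+1}{2\kappa x}+\frac{\lambda+3}{12}+O(x).
\]
So the residue at $z=1$ is $-(\kappa+1)/2\kappa$, and
$\zeta_\kappa(0)=(\lambda+3)/12$. Subtracting $(\kappa j)^{1-z}/(z-1)$ from the sum
over $l$ shows that near $z=2$
\[
\zeta_\kappa(z)=\frac{1}{\kappa(z-2)}+C_0-\frac{1+\log\kappa}{\kappa}+O(z-2).
\]
Moving the contour to $\re z=-1$, we obtain
\[
\log\cG_1(v)=-\frac{a^2}{\kappa}\Big(\log\frac a\kappa-\frac32\Big)
-\frac{\kappa+1}{2\kappa}\pi a+\frac{\lambda+3}{6}\log a+2\zeta_\kappa'(0)+O(a^{-1}).
\]
This is \eqref{omega}. The remainder is the integral over $\re z=-1$, and its $k$th
derivative is $O(a^{-1-k})$.

\end{document}
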